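\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\operatorname{I}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\U}{\mathsf U}

\title{Large deviations for the stadium billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a full large deviations principle for the empirical measure of the billiard flow in every Bunimovich stadium, with an explicit rate functional. Long series of bounces between the flat walls act as the heavy-tailed waiting times of a renewal process. The rate functional is not the one predicted by the thermodynamic formalism. It is not convex, and the rate function of a smooth observable can have a jump.
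\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations from chaotic billiards}
In a uniformly hyperbolic system, the volume of the set of orbits which imitate an invariant measure $\mu$ up to time $t$ decays at the exponential rate $\lambda(\mu)-h(\mu)$, Lyapunov exponent minus entropy \cite{Ki,Y}. For dispersing billiards, spectral methods give a large deviations principle for time averages near their mean \cite{MN,RY}.

The stadium is the standard mechanical example of intermittent chaos. It is ergodic \cite{B}, but its orbits linger near a family of neutral periodic orbits. Correlations decay polynomially \cite{Ma,CZ}, the central limit theorem has an anomalous normalization \cite{BG}, and the available bounds on deviations are polynomial \cite{Me}. These bounds do not say which deviations are exponentially unlikely, or whether they have a rate. To our knowledge, no large deviations principle at exponential speed was known for the stadium.

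We settle this question using an idea of Lefevere, Mariani and Zambotti \cite{LMZ}. They showed that, for a renewal process, waiting times comparable with $t$ must be recorded as mass at infinity and charged a separate linear cost. In the stadium the waiting times are the durations of the trips from one semicircle to the other.

\subsection{A motivating example}
Fix $a>0$ and let $\mathcal Q$ be the set of points of the plane within distance $1$ of $[-a,a]\times\{0\}$. It consists of a rectangle and two half-discs, the \emph{caps}. Let $\Phi_t$ be the unit speed billiard flow on $\cX:=\mathcal Q\times S^1$. The initial condition is always distributed according to the Liouville probability $\bar\mu$. For $x\in[-a,a]$ let $\beta_x$ be the invariant probability on the vertical periodic orbit with abscissa $x$.

\begin{theorem}\label{t:avg}
For every $f\in C(\cX)$ the law of $C_t/t$, where $C_t:=\int_0^tf\circ\Phi_s\,ds$, satisfies a large deviations principle with speed $t$ and a good rate function $J_f$. This function vanishes on the smallest interval containing $\bar\mu(f)$ and all the numbers $\beta_x(f)$.

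There is a smooth $f$ with $\bar\mu(f)<1$ for which $J_f$ vanishes on $[\bar\mu(f),1]$, and is finite and bounded away from $0$ on $]1,2]$.
\end{theorem}

In particular $J_f$ need not be convex, so it cannot be obtained from the G\"artner--Ellis theorem.

\subsection{Empirical measures}
We deduce Theorem~\ref{t:avg} from a result on the law $\mathbf P_t$ of
\[
\mu_t:=\frac1t\int_0^t\delta_{\Phi_s}\,ds\in\cP(\cX),
\]
where $\cP(\cX)$ carries the weak topology.

A \emph{crossing} is a trip through the rectangle from one cap to the other. The \emph{junctions} are the four points where the curvature of $\partial\mathcal Q$ jumps. Leave aside the vertical periodic orbits and the two orbits gliding along $\partial\mathcal Q$. Any other orbit is called \emph{regular} if it never meets a junction, and a \emph{junction orbit} if it is periodic and meets one. There are at most countably many junction orbits $\gamma$ (Lemma~\ref{l:count}), and $\mu_\gamma$ denotes the invariant probability on $\gamma$.

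\subsection{The large deviations rate functional}
For a finite measure $\rho$ on $[-a,a]$, of mass $|\rho|$, set $\beta_\rho:=\int\beta_x\,\rho(dx)$. Let $\U$ be the uniform probability on $[-a,a]$. We need two sets of profiles $\rho$.

Let $\cB_0$ be the set of measures of mass less than $1$ of the form
\begin{equation}\label{e:B0}
\rho=\big(T+T'\mathbf 1_{E'}+T''\mathbf 1_{E''}\big)\,\U,\qquad T',T''\ge0,\qquad T\ge\tfrac12(T'+T''),
\end{equation}
where each of $E',E''$ is a subinterval of $[-a,a]$ containing $a$ or $-a$.

A \emph{chain} is a finite sequence of positive numbers $T_1,\dots,T_l$ whose consecutive ratios lie in $[1/3,3]$. Let a point travel back and forth between the ends of $[-a,a]$, starting from either end, and making its $i$-th trip at constant speed in time $T_i$. Its occupation measure during a time interval of length $1$ is a probability on $[-a,a]$. Let $\cB_1$ be the closure of the set of these probabilities.

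Let $\Delta$ be the set of $\mu\in\cP(\cX)$ of the form
\begin{equation}\label{e:Delta}
\mu=\alpha_0\mu_0+\sum_\gamma\alpha_\gamma\mu_\gamma+\beta_\rho,\qquad \alpha_0,\alpha_\gamma\ge0,\qquad\rho\in\cB_0\cup\cB_1,
\end{equation}
where $\mu_0$ is an invariant probability carried by regular orbits. Write $h(\mu_0)$ for its entropy and $\lambda(\mu_0)$ for its mean positive Lyapunov exponent, both per unit time. For a junction orbit, let $\xi_\gamma>0$ be the harmonic mean of the slowest rates at which orbits move away from $\gamma$ in forward and in backward time; see \eqref{e:xi}.

\begin{definition}
The functional $\I\colon\cP(\cX)\to[0,+\infty]$ is
\begin{equation}\label{e:I}
\I(\mu):=\begin{cases}
\alpha_0\big(\lambda(\mu_0)-h(\mu_0)\big)+\sum_\gamma\alpha_\gamma\xi_\gamma&\text{if $\mu\in\Delta$ is as in \eqref{e:Delta},}\\
+\infty&\text{if $\mu\notin\Delta$.}
\end{cases}
\end{equation}
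Here $\lambda-h=+\infty$ when $\lambda=+\infty$, and $0\cdot\infty=0$.
\end{definition}

\begin{prop}\label{p:good}
The functional $\I$ has compact sublevel sets. It vanishes at $(1-|\rho|)\bar\mu+\beta_\rho$ for all $\rho\in\cB_0\cup\cB_1$, and it is not convex.
\end{prop}

\subsection{The large deviations principle for the empirical measure}
Our main result is the following.

\begin{theorem}\label{t:main}
For every $a>0$, the family $(\mathbf P_t)$ satisfies a large deviations principle with speed $t$ and good rate $\I$. That is, for closed $\mathcal C$ and open $\mathcal O$ in $\cP(\cX)$,
\[
\varlimsup_{t\to\infty}\frac1t\log\mathbf P_t(\mathcal C)\le-\inf_{\mathcal C}\I,\qquad
\varliminf_{t\to\infty}\frac1t\log\mathbf P_t(\mathcal O)\ge-\inf_{\mathcal O}\I .
\]
\end{theorem}

\subsubsection*{Comments on the rate functional}
The term $\beta_\rho$ is the mass at infinity. It costs nothing, and this produces the flat stretch of $J_f$. Its shape, however, is constrained. Complete long crossings contribute a multiple of $\U$, and only the crossings in progress at times $0$ and $t$ can contribute anything else. The durations of consecutive crossings differ by a factor of at most $3$, which gives the constant $\frac12=\sum_{j\ge1}3^{-j}$ in \eqref{e:B0}. These constraints produce the jump of $J_f$.

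The theorem concerns the flow. We do not treat the collision map, for which sliding along the arcs is a second source of long waiting times.

\subsection{Relation with earlier work}
From \cite{LMZ} we take the splitting \eqref{e:Delta} into a regular part and linearly charged singular parts, and the scheme of the proof. The upper bound uses lower semicontinuous test functions whose exponential moments can be summed block by block. The lower bound imitates the singular parts by long finite excursions. Profiles due to an unfinished crossing appear in \cite{LMZ2}, for a particle with independent random speeds.

For smooth interval maps, a full principle with a convex rate functional is proved in \cite{CRT}. Large deviations are studied in connection with the pressure at infinity in \cite{IJV}.

The crossings of the stadium are not independent, and the main work is to replace the renewal property. Pesin theory does not suffice, because invariant measures of billiards may give too much weight to neighborhoods of the singularities; see \cite{CDLZ} for dispersing examples. We use instead the continuity of the dynamics: a singularity folds a path without disconnecting it. Our estimate on the diameters of paths is modelled on Kato's continuum-wise expansiveness \cite{Ka}. The area count in Lemma~\ref{l:connect} is a version of the Sinai--Chernov tail bound \cite{SC,LW}. The invariant cones \cite{B,W} and the factor $3$ \cite{Ma,CZ,BG} are classical.

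The only theorem on the stadium that we use without proof is Bunimovich's: \emph{for every $a>0$, the flow is ergodic for $\bar\mu$} \cite{B}, \cite[Chapter 8]{CM}.

\section{The functional $\I$}
In this section we express the terms of \eqref{e:I} through a return map. Unless otherwise indicated, the constants $c,C$ and those implied by $\asymp$ depend only on $a$.

\subsection{The crossing map}
When the particle passes through one of the segments $\{\pm a\}\times[-1,1]$, rotate the table by $\pi$ if necessary so that it moves to the right. Let $\theta$ be its direction and $y$ its height, and set $p:=y\cos\theta$ and $\psi:=\arccos|p|$. Then $(\theta,p)$ lies in the convex set
\[
\cD:=\{|\theta|\le\pi/2,\ |p|\le\cos\theta\}=\{|\theta|\le\psi\}.
\]
In a cap, $p$ is conserved and each reflection turns the velocity by $2\psi$. So a visit with $k\ge1$ reflections acts by
\[
F_1(\theta,p)=\big(\theta\pm(\pi-2k\psi),\,p\big),
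\]
where $\pm$ is the sign of $p$, and $k$ is such that the image lies in $\cD$. For $k=1$ both signs give $\theta+2\arcsin p$. Unfolding the flat walls shows that a crossing lasts $2a/\cos\theta$ and acts by
\[
F_2(\theta,p)=(-1)^m\big(\theta,\ p+2a\sin\theta-2m\cos\theta\big),\qquad |y+2a\tan\theta-2m|\le1,
\]
with $m\in\mathbb Z$.

The boundary $\partial\cD$ corresponds to the junctions. Take one copy of $\cD$ for each cap and identify $(\psi,p)$ with $(-\psi,p)$. This gives a compact space $\Sigma$. Its \emph{poles} $|p|=1$ correspond to the gliding orbits, and its \emph{vertices} $|\theta|=\pi/2$ to the vertical ones. Let $\Sigma_0$ be the complement of these points. The map $F:=F_2\circ F_1$ exchanges the two copies. It is an ergodic area-preserving homeomorphism of $\Sigma_0$, and it extends continuously to the poles.

We write $z_j:=F^jz$ and $z_{j+1/2}:=F_1z_j$. The piece of orbit from $z$ to $z_1$ is a \emph{step}. Let $\tau(z)$ be its duration and $\Theta(z)$ its occupation measure on $\cX$. Both are continuous away from the vertices. We use the norm $|\theta|+|p|$ on $\cD$ and the induced path distance $d$ on $\Sigma$, the two copies being at distance $10$. The map $z\mapsto(|\theta|,p)$ is $1$-Lipschitz for $d$.

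The \emph{letter} of a step records the cap, $k$, $m$ and, if $k\ge2$, the sign of $p$. Its \emph{cell} is the closed subset of $\cD$ where the corresponding formulae apply. The \emph{cylinder} of a word is the set where the formulae of its letters apply in succession. An orbit meeting a junction has several codings.

Two points of $\cD$ form an \emph{increasing pair} if $(\theta-\theta')(p-p')\ge0$, and a \emph{decreasing pair} if this product is $\le0$. A curve is increasing, or decreasing, if all its pairs are. Time reversal $(\theta,p)\mapsto(\theta,-p)$ conjugates $F_i$ with $F_i^{-1}$ and exchanges the two notions.

\begin{lemma}\label{l:basic}
There are $\ell_0>0$, $\Lambda>1$ and $C_0$ with the following properties.
\begin{enumerate}
\item On each cell
\[
DF=\pm\begin{pmatrix}1&\sigma\\ \ell&1+\ell\sigma\end{pmatrix},\qquad 2\le\sigma\asymp k^2,\qquad \ell_0\le\ell\asymp1+|m|\asymp\tau .
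\]
If $A,B$ are products of such matrices, then $\|AB\|\ge c\|A\|\|B\|$, and the lower right entry of $A$ has modulus at least $c\|A\|$.
\item The map $F$ sends an increasing pair in a cell to an increasing pair, and multiplies its distance by at least $\Lambda$. The same holds for $F^{-1}$ and decreasing pairs in the image of a cell.
\item Let $K$ be a compact subset of the interior of $\cD$. For each $N$, the points $z$ near $K$ with $z_j\in\partial\cD$ for some $j\in\{\frac12,1,\dots,N\}$ lie on finitely many decreasing curves. Near $K$, these curves and all preimages of decreasing curves have slopes in $[-1/\kappa_1,-\kappa_1]$, where $\kappa_1\in\,]0,1[$ depends only on $K$. The same holds for negative times and increasing curves, with slopes in $[\kappa_1,1/\kappa_1]$.
\item The ball of radius $c\|DF(z)\|^{-3}$ around $z\in\Sigma_0$ meets at most $C_0$ cells. On it, $\tau$ and the moduli of the entries of $DF$ vary by a factor of at most $C_0$.
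\item The ratio of the durations of two consecutive crossings lies in $[1/3,3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Up to sign, $DF_1$ and $DF_2$ are shears with coefficients $\sigma=2k/\sin\psi$ and $\ell=2a\cos\theta+2m\sin\theta$. Since $|y|\le1$, we have $m\sin\theta\ge0$ and $\big||m|-a|\tan\theta|\big|\le1$. Also $|k-\pi/(2\psi)|\le1$, so a cap visit lasts at most $2(k+1)\sin\psi\le C$. The orders of magnitude follow. In a product of these matrices, the second column is at least twice the first and has slope at least $\ell_0$. This gives the last assertions.

(2) The formulae for $F_1$ and $F_2$ change along the curves
\[
\theta=\pm\big((2k+1)\psi-\pi\big),\qquad p=j\cos\theta-2a\sin\theta\quad(j\text{ odd}).
\]
On the second family $j\sin\theta\ge0$, because $|y|\le1$. Hence all these curves have negative slope, and an increasing curve can cross each of them in one direction only. So the segment joining an increasing pair of a cell stays in the cell. Its image is an increasing curve, whose length equals the distance between its ends. By (1) we can take $\Lambda=1+\min(\ell_0,2)$. The second claim follows by time reversal.

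(3) These points lie on preimages of the curves just listed, and $N$ steps from a compact set involve finitely many cells. The inverse of $DF_2$ maps decreasing vectors to vectors of slope at most $-\ell_0$, and the second family of curves has slope at most $-c$. The inverse of $DF_1$ maps a slope $-s$ to $-1/(\sigma+1/s)$, and $\sigma$ is bounded near $K$. The first family has slope $-\sin\psi/(2k+1)$. Negative times are treated in the same way.

(4) We have $\psi^2\asymp1-|p|\asymp1/\sigma$ and $\|DF\|\asymp\ell\sigma$. So $1/\psi$, and hence $k$, varies by $O(1)$ on the ball. The exit angle $\theta'$ satisfies $\cos\theta'\asymp1/\ell$, and $|\theta'|$ varies by at most $Cc\,\ell^{-2}$. So $|\tan\theta'|$, and hence $|m|$, varies by $O(1)$.

(5) By symmetry let $\theta=\pi/2-u\ge0$, so that $|\arcsin p|\le u$. If $u<\pi/6$, then either $k=1$ and $\pi/2-\theta'=u-2\arcsin p$, or $k=2$, $p>0$ and $\pi/2+\theta'=4\arcsin p-u$. Both quantities are at most $3u$, so $\cos\theta'\le3\cos\theta$. This is trivial if $u\ge\pi/6$. Time reversal gives the opposite bound.
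\end{proof}

In particular $F$ is locally bi-Lipschitz on $\Sigma_0$. By (2), a regular orbit is determined by its letters.

An invariant measure $\mu_0$ on regular orbits equals $\int\Theta\,d\nu_0$ for a unique finite $F$-invariant measure $\nu_0$. Let $H_r$ be the entropy of the law of the first $r$ letters under $\nu_0/|\nu_0|$. Then
\begin{equation}\label{e:lh}
\lambda(\mu_0)=\lim_{r\to\infty}\frac1r\,\nu_0\big(\log\|DF^r\|\big),\qquad h(\mu_0)=|\nu_0|\lim_{r\to\infty}\frac{H_r}r .
\end{equation}
The second identity is Abramov's formula. We use it only when $\lambda(\mu_0)<\infty$. In that case $\log k$ and $\log(1+|m|)$ are integrable, so $H_1<\infty$.

\subsection{Junction orbits}

\begin{lemma}\label{l:count}
There are at most countably many junction orbits. Every finite $F$-invariant measure on $\Sigma_0$ is carried by regular orbits and junction orbits.
\end{lemma}

\begin{proof}
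A point whose orbit meets a junction both in the past and in the future lies on one of countably many strictly increasing curves, and on one of countably many strictly decreasing curves. So there are countably many such points. By Poincar\'e recurrence, almost every non-regular point is of this kind. Finally, the atoms of a finite invariant measure are periodic.
\end{proof}

Fix a junction orbit $\gamma$, of period $T_\gamma$ and with $N_\gamma$ steps. In the rest of this section constants may depend on $\gamma$. Choose a vertical segment inside the rectangle which some crossing of $\gamma$ meets away from the walls. This splits that crossing into two maps of the same form as $F_2$. Let $G$ be the return map along $\gamma$ to this section, in coordinates $(\theta,p)$ centered at $\gamma$. Let $Q_\pm$ be the two closed increasing quadrants and $Q'_\pm$ the two closed decreasing ones.

As in the proof of Lemma~\ref{l:basic}, the singularities of $G$ near $0$ lie on finitely many curves of finite negative slope. So on a cone around $Q_\pm$, near $0$, the map $G$ is a single smooth branch $G_\pm$. The entries of $DG_\pm$ are non-zero and of one sign, so $G_\pm$ maps $Q_\pm$ into $Q_+$ or into $Q_-$.

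Hence the initial quadrant determines all the later branches, and their sequence is eventually periodic. Distances to $0$ grow geometrically, so distortion is bounded. Therefore there are $\lambda^+(Q_\pm)>0$ such that
\begin{equation}\label{e:branch}
\|DG^n(z)\|\asymp|G^nz|/|z|\asymp e^{n\lambda^+(Q_\pm)},\qquad z\in Q_\pm\setminus\{0\},
\end{equation}
as long as the orbit stays near $0$. The same holds for $G^{-1}$ on $Q'_\pm$, with exponents $\lambda^-(Q'_\pm)$. Set $\lambda^+:=\min\lambda^+(Q_\pm)$, $\lambda^-:=\min\lambda^-(Q'_\pm)$, and
\begin{equation}\label{e:xi}
\xi_\gamma:=\frac1{T_\gamma}\,\frac{2\lambda^+\lambda^-}{\lambda^++\lambda^-},\qquad c_\gamma:=\frac{\lambda^+-\lambda^-}{\lambda^++\lambda^-}\in\,]-1,1[ .
\end{equation}

\begin{lemma}\label{l:gamma}
There is $C$ such that, for every $r\ge1$, the regular points $z$ close enough to $\gamma$ have at most $Cr$ different words of length $r$, and satisfy
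\[
\log\|DF^r(z)\|+c_\gamma\log\frac{d(z,\gamma)}{d(z_r,\gamma)}\ge\frac r{N_\gamma}T_\gamma\xi_\gamma-C .
\]
\end{lemma}

\begin{proof}
Up to bounded errors we may work with $G^n$, where $n=\lfloor r/N_\gamma\rfloor$. The orbit lies in decreasing quadrants before some time $j$, and in increasing quadrants from then on. Its word is determined by $j$, by two quadrants and by the letters of the transition. This gives the count.

Let $L^-:=\log(|z|/|G^jz|)$ and $L^+:=\log(|G^nz|/|G^jz|)$. By \eqref{e:branch}, $L^-\ge j\lambda^--C$ and $L^+\ge(n-j)\lambda^+-C$. By \eqref{e:branch} and Lemma~\ref{l:basic}(1), the left hand side of the claimed inequality is $(1-c_\gamma)L^++(1+c_\gamma)L^-+O(1)$. It remains to note that $(1-c_\gamma)\lambda^+=(1+c_\gamma)\lambda^-=T_\gamma\xi_\gamma$.
\end{proof}

\section{Upper bound}
We prove that for every $\mu\in\cP(\cX)$
\begin{equation}\label{e:up}
\inf_{\mathcal V\ni\mu}\varlimsup_{t\to\infty}\frac1t\log\mathbf P_t(\mathcal V)\le-\I(\mu),
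\end{equation}
where $\mathcal V$ runs over open sets. Since $\cP(\cX)$ is compact, this gives the upper bound for closed sets.

\subsection{Limit points of the empirical measure}
Let $\nu_t:=\frac1t\sum_j\delta_{z_j}$, the sum being over the entrances into the caps during $[0,t]$. There are at most $1+t/(2a)$ of them.

\begin{lemma}\label{l:limit}
Suppose that $\mu_t\to\mu$ along a sequence of regular orbits and of times $t\to\infty$. Then $\nu_t$ converges to an $F$-invariant measure $\nu$ which depends only on $\mu$. It has no mass at the vertices, and
\begin{equation}\label{e:limit}
\mu=\int\Theta\,d\nu+\beta_\rho\qquad\text{with }\rho\in\cB_0\cup\cB_1 .
\end{equation}
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\nu_t\to\nu$. The complete steps fit into $[0,t]$, and $\tau\to\infty$ at the vertices. So $\nu(\tau)\le1$ and $\nu$ does not charge the vertices. Continuity of $F$ then gives invariance.

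Let $\varphi_R$ be continuous, with $\mathbf 1_{\tau\le R}\le\varphi_R\le\mathbf 1_{\tau\le2R}$. The complete steps, weighted by $\varphi_R$, contribute $\int\varphi_R\Theta\,d\nu$ to $\mu$. Moreover $\Theta/\tau\to\beta_\U$ as $\tau\to\infty$. Letting $R\to\infty$, we see that along a further subsequence the complete steps contribute $\int\Theta\,d\nu+T\beta_\U$ for some $T\ge0$. The incomplete steps at times $0$ and $t$ contribute measures on vertical orbits.

Thus $\mu=\int\Theta\,d\nu+\beta_\rho$ for some $\rho$. The first term does not charge the vertical orbits, so $\mu$ determines $\nu$, and the whole sequence $\nu_t$ converges.

If $\nu=0$, there are $o(t)$ steps, and the time spent in the caps is $o(t)$. Then $\rho\in\cB_1$ by Lemma~\ref{l:basic}(5).

If $\nu\ne0$, then $|\rho|<1$ and the number of steps diverges. By Lemma~\ref{l:basic}(5) the incomplete steps last $O(t)$, so we may assume that they last $T't+o(t)$ and $T''t+o(t)$. They contribute the terms $T'\mathbf 1_{E'}\U$ and $T''\mathbf 1_{E''}\U$ of \eqref{e:B0}. For fixed $j$, the $j$-th step after the first one lasts at least $3^{-j}T't+o(t)$, and similarly at the other end. Hence $T\ge(T'+T'')\sum_{j\ge1}3^{-j}$, and $\rho\in\cB_0$.
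\end{proof}

\subsection{Free energy}
Fix $r\ge1$, a strictly positive probability $q$ on words of length $r$, and a finite set $\mathcal G$ of junction orbits. For a regular point $z$, with first $r$ letters $w(z)$, set
\begin{equation}\label{e:g}
\begin{gathered}
V(z):=\sum_{\gamma\in\mathcal G}c_\gamma\log d(z,\gamma),\\
g(z):=\log\|DF^r(z)\|+V(z)-V(z_r)+\log q(w(z)).
\end{gathered}
\end{equation}

\begin{prop}\label{p:free}
There are $C$, depending only on $a$, and $C_{\mathcal G}$ such that for all $n\ge1$
\[
\int_\Sigma\exp\Big(\sum_{i<n}g(z_{ir})\Big)\,dz\le C_{\mathcal G}\,C^n .
\]
\end{prop}

\begin{proof}
Let $N=nr$. By Lemma~\ref{l:basic}(1), on the cylinder of a word $w_1\cdots w_n$ the integrand is at most
\[
C^n\,q(w_1)\cdots q(w_n)\,\|DF^N(z)\|\,e^{|V(z)|+|V(z_N)|}.
\]
On this cylinder the map $z\mapsto(\theta(z),p(z_N))$ is injective, by Lemma~\ref{l:basic}(2) and its proof. Its Jacobian is at least $c\|DF^N(z)\|$.

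Next, $e^{|V(z)|}\le C_{\mathcal G}\big(1+\sum_bd(z,b)^{-\bar c}\big)$, where $b$ runs over the points of the orbits in $\mathcal G$ and $\bar c=\max|c_\gamma|<1$. Since $d(z,b)$ dominates both $\big||\theta|-|\theta_b|\big|$ and $|p-p_b|$, the function $e^{|V|}$ is bounded by an integrable function of $\theta$ alone, and also by one of $p$ alone. So the integral over the cylinder is at most $C_{\mathcal G}C^n\prod_iq(w_i)$. Now sum over the words.
\end{proof}

\begin{lemma}\label{l:dual}
Let $\mu$ and $\nu$ be as in Lemma~\ref{l:limit}, and let $\eps>0$ and $M<\I(\mu)$. For all large $r$ there are $g$ as in \eqref{e:g} and $f\in C(\Sigma)$ such that $\nu(f)>rM$ and
\[
f(z)\le g(z)+\eps\sum_{j<r}\tau(z_j)\qquad\text{for all regular $z$.}
\]
\end{lemma}

\begin{proof}
Let $\nu_0$ be the regular part of $\nu$. Take for $q$ the average of three probabilities:
\begin{itemize}
\item the law of $w$ under $\nu_0/|\nu_0|$;
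\item the uniform law on the words of Lemma~\ref{l:gamma}, for $\gamma\in\mathcal G$;
\item the product law with letter weights proportional to $k^{-3/2}(1+|m|)^{-2}$.
\end{itemize}
If one of the first two is undefined, replace it with the third. By the third law and Lemma~\ref{l:basic}(1),
\begin{equation}\label{e:glow}
g\ge V-V\circ F^r+\sum_{j<r}\Big(\tfrac12\log k_j-\log(1+|m_j|)-C\Big).
\end{equation}
The function $V-V\circ F^r$ is bounded, because $F$ is bi-Lipschitz near each $\gamma$. Being a bounded coboundary, it has integral zero for every finite invariant measure under which $V$ is finite.

By \eqref{e:glow}, $g+\eps\sum_{j<r}\tau\circ F^j$ is bounded below. Its lower semicontinuous envelope $\underline g$ on $\Sigma$ is thus an increasing limit of continuous functions. It suffices to show that $\nu(\underline g)>rM$.

If $\nu$ charges a pole, or if $\nu_0(\log\|DF\|)=\infty$, then \eqref{e:glow} gives $\nu(\underline g)=\infty$. Here we use that $\log(1+|m|)\le C\tau$ is integrable. Otherwise $\mu\in\Delta$ by Lemma~\ref{l:count}, and we split $\nu(\underline g)/r$ into three parts as $r\to\infty$.

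The function $g$ is continuous at regular points. By \eqref{e:lh}, $\nu_0$ contributes at least $\alpha_0(\lambda(\mu_0)-h(\mu_0))-o(1)$. An orbit $\gamma\in\mathcal G$ has $\nu$-mass $\alpha_\gamma N_\gamma/T_\gamma$, and by Lemma~\ref{l:gamma} it contributes at least $\alpha_\gamma\xi_\gamma-o(1)$. By \eqref{e:glow}, the other junction orbits contribute at least $-C\sum_{\gamma\notin\mathcal G}\alpha_\gamma$. Choose $\mathcal G$ large, and then $r$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, upper bound]
If $\mu$ is not a limit as in Lemma~\ref{l:limit}, some neighborhood of $\mu$ has probability zero for large $t$. Otherwise let $\nu$ be as in that lemma. We may assume that $0<M<\I(\mu)$, and we take $f,g$ from Lemma~\ref{l:dual}. By Lemma~\ref{l:limit}, there is a neighborhood $\mathcal V$ of $\mu$ such that $\mu_t\in\mathcal V$ implies $\nu_t(f)>rM$ for large $t$.

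Discard the last $r$ terms of $\nu_t(f)$ and group the others by the residue of their index modulo $r$. For one of the groups we get
\[
\sum_{i<n}g(z_{ir})\ge(M-\eps)t-r\|f\|_\infty,
\]
where $z$ is an entrance point during $[0,t]$ and $n\le1+t/(2ar)$. The probability of visiting a set $E\subset\Sigma$ during $[0,t]$ is at most $Ct$ times its area. Proposition~\ref{p:free} and Markov's inequality, summed over $n$, give
\[
\varlimsup_{t\to\infty}\frac1t\log\mathbf P_t(\mathcal V)\le-M+\eps+C/r .
\]
This proves \eqref{e:up}.
\end{proof}

\section{Lower bound}
We build sets of orbit segments, called passages, which can be concatenated freely. They replace the independent waiting times of \cite{LMZ}. All paths below are Lipschitz, and subpaths may be run in either direction.

\subsection{Passages}
Fix a compact set $K$ in the interior of the two copies of $\cD$, and numbers $\kappa\in\,]0,1[$, $\delta\ge\eta>0$ and $\eta'>0$.

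A \emph{u-path} is a path in $K$ of diameter at least $\delta$ with the following property. In each subpath $\Gamma$ with $\diam\Gamma\ge\eta$, every pair which is not increasing is at distance at most $\kappa\diam\Gamma$. An \emph{s-path} is defined in the same way, with ``decreasing'' in place of ``increasing''. An \emph{approach} to an s-path $S$ is a path in $\cD$ which starts on $S$, has diameter at least $\eta$, and in which every pair that is not increasing is at distance at most $\eta'$.

\begin{definition}
A \emph{passage} of length $n$ and cost $J$ is a compact set $P\subset\Sigma_0$, on which $\|DF^n\|\le J$, together with an s-path $S\subset P$. We require that every approach to $S$ has an initial part which lies in $P$ and is mapped by $F^n$ onto a u-path.
\end{definition}

\begin{lemma}\label{l:connect}
Given $K$, there is $\kappa$ with the following property. For every small $\delta$ there is $\eta$, and then for every $\eta'$ there is $n_0$, such that for every u-path $\Gamma$ and every s-path $S$, some $F^n$ with $n\le n_0$ maps a subpath of $\Gamma$ onto an approach to $S$. On this subpath, $\|DF^n\|$ and the duration of the $n$ steps are at most $n_0$.
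\end{lemma}

\begin{proof}
Take $\kappa:=\kappa_1^2/200$, with $\kappa_1$ from Lemma~\ref{l:basic}(3). Let $\chi:=\cos\theta-|p|$. This function is $1$-Lipschitz and vanishes exactly on $\partial\cD$. Put $C_1:=8\Lambda(2+1/\ell_0)$. Call $z$ \emph{forward clear} if $\chi(z_j)>C_1\eta\Lambda^{-j}$ for all $j\in\{0,\frac12,1,\dots\}$, and \emph{backward clear} if the same holds for $z_{-j}$. Since area is preserved, the points for which the condition fails at some $j>N$ have area at most $C\eta\Lambda^{-N}$. Fix $N$ such that this is less than $\kappa^2\delta\eta/32$.

\emph{Step 1: subdividing a u-path.} On a subpath of $\Gamma$ of diameter at least $\eta$, the diameter is attained by an increasing pair. So it equals the length of the range of $\theta+p$. Start from a subpath whose range has length $\delta$. Cut this range into ten equal intervals, and over each of them choose a subpath which runs from one end of the interval to the other and stays over it. Repeating this gives $10^i$ subpaths of generation $i$, of diameter $10^{-i}\delta$, as long as $10^{-i}\delta\ge\eta$.

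Consider one of the finitely many curves of Lemma~\ref{l:basic}(3), and a subpath of diameter $b$. Suppose that two of its points are within $\kappa b$ of the curve. If the pair is not increasing, its distance is at most $\kappa b$. If it is increasing, the slope bounds show that its distance is at most $6\kappa b/\kappa_1<b/20$. So at most two of the ten children come within $\kappa b$ of the curve. Hence at most $2^i$ subpaths of generation $i$ come within $10^{-i}\kappa\delta$ of it.

Therefore, for some $i$ independent of $\Gamma$, half of the subpaths of generation $i$ keep this distance from all the curves. By compactness, $\chi(z_j)$ is bounded below near these subpaths for $j\le N$, uniformly in $\Gamma$. Take $\eta=10^{-i'}\delta$ with $i'$ large. Then $\Gamma$ has at least $\delta/(2\eta)$ subpaths of generation $i'$ such that the condition defining forward clearance holds for $j\le N$ within distance $\eta$ of them.

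Fix a grid of squares of side $\kappa\eta/4$. On each of these subpaths choose a point in the middle of its range, and the square containing it. These squares are distinct, and their total area is at least $\kappa^2\delta\eta/32$. So one of them contains a set of forward clear points of positive area. Let $\Gamma'$ be the corresponding subpath.

In the same way, with $\theta-p$ in place of $\theta+p$ and after decreasing $\eta$, the path $S$ has a subpath $S'$ of diameter $\eta$ whose square contains a set of backward clear points of positive area.

\emph{Step 2: a connecting rectangle.} By ergodicity there are arbitrarily large $n$, and forward clear points $v$ in the first square, such that $v_n$ is backward clear and lies in the second square. There are finitely many pairs of squares, so we use only finitely many pairs $(v,n)$.

Starting from $v$, follow the level curve of $p(z_n)$ until $\theta$ has changed by $\pm4\eta$. This curve is decreasing at all times up to $n$, and its slope at time $0$ lies in $[-1/2,0]$. So the length travelled at time $j$ is at most $8\eta\Lambda^{1-j}$. From any of its points, move vertically until $p(z_n)$ has changed by $\pm4\eta$. The length travelled at time $j$ is at most $4\eta(1+1/\ell_0)\Lambda^{1+j-n}$. By the two clearance conditions, no image meets $\partial\cD$ during these motions.

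We obtain a topological rectangle $R$ in one cylinder, on which $(\theta(z),p(z_n))$ are coordinates ranging over a square of side $8\eta$. The set $R$ is a strip of width $O(\eta\Lambda^{-n})$ between two decreasing graphs. Its image $F^nR$ is a strip of the same order of width between two increasing graphs.

The two ends of $\Gamma'$ form increasing pairs with its middle point, at distance $\eta/2$, and the middle point is within $\kappa\eta$ of $v$. By the slope bounds and the choice of $\kappa$, the ends lie on opposite sides of $R$ when $n$ is large. So a subpath of $\Gamma'$ joins the two long sides of $R$ inside $R$. Likewise a subpath of $S'$ joins the two long sides of $F^nR$.

The image of the first subpath joins the short sides of $F^nR$, so it meets the second one. Follow it from a meeting point to a short side. The resulting path has diameter at least $\eta$. By Lemma~\ref{l:basic}(2), its decreasing pairs are within $\Lambda^{-n}\diam R\le\eta'$ if $n$ is large. It is therefore an approach to $S$. Since finitely many rectangles are used, $n_0$ exists.
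\end{proof}

Call a sequence of families of sets \emph{$(K,\kappa)$-admissible} if there is $\delta$ such that, for every $\eta\le\delta$ and all sufficiently small $\eta'$, the members of all sufficiently late families are passages. This property is preserved when $K$ is enlarged, and $\delta$ may always be decreased.

\subsection{Passages around an orbit}
Fix $\eps,\delta_1>0$, and for $0\le j\le n$ write $\langle j\rangle:=\min(j,n-j)$. Step $j$ of a regular orbit $x$ is \emph{bad} if $\chi<\delta_1$ at $x_j$, $x_{j+1/2}$ or $x_{j+1}$. The segment $x_0,\dots,x_n$ is \emph{tame} if for all $0\le i\le n$:
\begin{itemize}
\item $\|DF(x_i)\|\le\delta_1^{-1}e^{\eps\langle i\rangle}$;
\item at most $\eps i$ of its first $i$ steps, and at most $\eps i$ of its last $i$ steps, are bad.
\end{itemize}
Its \emph{tube} of radius $\zeta$ is the set
\[
\{z:\ d(z_j,x_j)\le\zeta_j\text{ for }0\le j\le n\},\qquad\zeta_j:=\zeta e^{-3\eps\langle j\rangle}.
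\]

\begin{lemma}\label{l:tube}
Let $K_0$ be a compact subset of the interior of $K$. Let $\eps$ be small in terms of $\kappa$, let $\delta_1>0$, and let $\zeta$ be small in terms of all these data. Then the families of tubes of tame segments of length $n$ with ends in $K_0$ form a $(K,\kappa)$-admissible sequence. The cost of a tube is $(1+\eps)^nC_0^{\eps n}\|DF^n(x_0)\|$. Among segments with distinct words, each tube meets at most $C_0^{\eps n}$ tubes.
\end{lemma}

\begin{proof}
Choose $r$ with $4\Lambda^{-r/4}<\kappa$. Take $\eps<1/r$ with $C_0^{2\eps}\le\Lambda^{1/2}$ and $e^{3\eps}\le\Lambda^{1/4}$. Then none of the first or last $r$ steps is bad.

For small $\zeta$, Lemma~\ref{l:basic}(4) applies to the ball of radius $2\zeta_j$ around $x_j$. If step $j$ is not bad, this ball lies in the interior of one cell, and the entries of $DF$ vary on it by a factor of at most $1+\eps$. The claims on the cost and on intersections follow.

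Let $\Gamma$ be a path in the tube and $d_j:=\diam F^j\Gamma$. Classify its points by their first $2i$ letters and by the signs of $\theta$ at times $0$ and $2i$. There are at most $4C_0^{2\eps i}$ classes. At time $i$, any pair in one class is increasing or decreasing. By Lemma~\ref{l:basic}(2), its distance is at most $\Lambda^{-i}\max(d_0,d_{2i})$. Since $F^i\Gamma$ is connected, we can add these diameters. The same argument applies at the other end, so for $i\le n/2$
\begin{equation}\label{e:max}
d_i\le4\Lambda^{-i/2}\max(d_0,d_{2i}),\qquad d_{n-i}\le4\Lambda^{-i/2}\max(d_n,d_{n-2i}).
\end{equation}
We draw two consequences.

(a) Apply \eqref{e:max} with $i=r,2r,4r,\dots$, until $i>n/4$. This gives $d_{n-r}\le\max(d_n,8\zeta\Lambda^{-n/8})$. So $d_{n-r}\le d_n$ if $d_n\ge\eta$ and $n$ is large. The last $r$ letters are constant on the tube, so the decreasing pairs of $F^n\Gamma$ are within $\Lambda^{-r}d_n\le\kappa d_n$. This applies to all subpaths. Hence $F^n\Gamma$ is a u-path as soon as $d_n\ge\delta$. Symmetrically, $\Gamma$ is an s-path as soon as $d_0\ge\delta$.

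(b) Suppose that $d_j\le\zeta_j/2$ for all $j$, with equality for some $j$. By \eqref{e:max}, equality forces $\langle j\rangle<r$. During the first and last $r$ steps, the Lipschitz constants of $F^{\pm1}$ are bounded in terms of $\delta_1$. So there is $\delta>0$, independent of $n$ and $x$, such that $d_0\ge\delta$ if $j<r$, and $d_n\ge\delta$ if $j>n-r$.

To construct $S$, take the longest horizontal segment starting to the right from $x_n$ whose preimage $S$ under $F^n$ satisfies $d_j\le\zeta_j/2$ for all $j$. Equality holds for some $j$. It cannot hold for $j>n-r$, because the segment expands under the first $r$ backward steps. By (b) and (a), $S$ is an s-path.

Now take an approach to $S$, and let $\Gamma$ be its longest initial part with $d_j\le\zeta_j/2$ for all $j$. This part lies in the tube. Classify its points by their first $i$ letters and by the sign of $\theta$ at time $i$. In one class, increasing pairs are within $\zeta\Lambda^{-i}$, and other pairs are within $\eta'$. Hence the diameter of $\Gamma$ in $\cD$ is at most
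\[
2C_0^{\eps i}\max(\eta',\zeta\Lambda^{-i}).
\]
This is less than $\eta$ if we choose $i$ large, then $\eta'$ small, and $n\ge i$. So $\Gamma$ is not the whole approach, and (b) applies. Since $d_0<\eta\le\delta$, we get $d_n\ge\delta$. By (a), $F^n\Gamma$ is a u-path.
\end{proof}

\subsection{Passages for the three terms of the decomposition}
We give signed measures on $\cX$ the norm dual to the bounded Lipschitz norm.

\begin{lemma}\label{l:family}
Let $\mu$ be either $\mu_\gamma$, or an ergodic probability on regular orbits with $\lambda(\mu)<\infty$. There is $K$ such that, for all $\kappa$ and $\eps'>0$, there are a $(K,\kappa)$-admissible sequence $(\cF_n)$ and times $t_n\to\infty$ with the following properties. The members of $\cF_n$ are disjoint, and have a common length and a common cost $J_n$ with
\[
\#\cF_n/J_n\ge e^{-t_n(\I(\mu)+\eps')}.
\]
The occupation measure of every orbit segment through a member is within $\eps't_n$ of $t_n\mu$.
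\end{lemma}

\begin{proof}
\emph{Regular measures.} Write $\mu=\int\Theta\,d\nu/\nu(\tau)$, where $\nu$ is an ergodic probability, and put $t_n:=n\nu(\tau)$. Choose $K_0$ with $\nu(K_0)>0.9$, a compact neighborhood $K$ of it, and a small $\eps$. Consider the points $x\in K_0$ such that
\begin{itemize}
\item $\|DF(x_i)\|\le\delta_1^{-1}e^{\eps|i|}$ for all $i\in\mathbb Z$;
\item for all $i\ge1$, at most $\eps i$ of the $i$ steps following $x$, and at most $\eps i$ of the $i$ steps preceding $x$, are bad.
\end{itemize}
They have measure greater than $3/4$ if $\delta_1$ is small. This follows from the integrability of $\log\|DF\|$ and from the maximal ergodic inequality. So for each $n$, the tame segments with ends in $K_0$ have measure at least $1/2$.

Let $\omega(x)$ be the oscillation of $\Theta$ on the ball of radius $\min(\zeta,c\|DF(x)\|^{-3})$ around $x$. By Lemma~\ref{l:basic}(4), $\omega\le C\tau$. Hence $\nu(\omega)<\eps$ for small $\zeta$.

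Apply the theorems of Birkhoff, Kingman and Shannon--McMillan--Breiman. For large $n$ they give at least $e^{t_nh(\mu)-\eps n}$ of these tame segments, with distinct words, such that
\[
\|DF^n(x_0)\|\le e^{t_n\lambda(\mu)+\eps n},\qquad \Big\|\sum_{j<n}\Theta(x_j)-t_n\mu\Big\|+\sum_{j<n}\omega(x_j)\le2\eps n .
\]
By Lemma~\ref{l:tube}, a proportion $C_0^{-\eps n}$ of their tubes can be chosen disjoint. These form $\cF_n$, provided $\eps$ is small in terms of $\eps'$.

\emph{Junction orbits.} Use the section of \eqref{e:branch}, with constants depending on $\gamma$. An increasing quadrant attaining $\lambda^+$ and a decreasing quadrant attaining $\lambda^-$ share a half-axis. Let $B$ be the ball of radius $ce^{-n}$ centered on this half-axis at distance $e^{-n}$ from $0$. For small $c$, its points follow the branches of the first quadrant in forward time, and those of the second in backward time.

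Fix a small $\zeta$ and set $n^\pm:=\lfloor(n+\log\zeta)/\lambda^\pm\rfloor$. By \eqref{e:branch}, the sets $G^{n^+}B$ and $G^{-n^-}B$ are at distance $\asymp\zeta$ from $0$. Let $P$ be the set of the last cap entrances preceding $G^{-n^-}B$, and let the passage end at the first entrance following $G^{n^+}B$. Both ends lie in a compact set $K$ independent of $n$, because the quadrants meet the relevant singular curves only at $0$.

The set $P$ lies in one cylinder. With $t_n:=(n^++n^-)T_\gamma$, its cost is $O(e^{2n})=O(e^{\xi_\gamma t_n})$, and its occupation measures are $t_n\mu_\gamma+o(t_n)$.

By bounded distortion there is $\delta>0$ such that any pair in $B$ at distance at least $ce^{-n}/2$ is $\delta$ apart at the end if it is increasing, and $\delta$ apart at the start if it is decreasing. Let $S$ be the preimage of a decreasing diameter of the ball with the same center and half the radius. It is an s-path.

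The points of an approach to $S$ which lie in $P$ are within $\max(\eta',C\Lambda^{-n^+})<\eta$ of each other. So the approach leaves $P$. Its starting point and its first exit point give a pair in $B$ at distance at least $ce^{-n}/2$. This pair is not $\delta$ apart at the start, so it is $\delta$ apart at the end. Decreasing pairs at the end are within $C\Lambda^{-n^+}\le\kappa\eta$. Hence the image is a u-path, and we take $\cF_n=\{P\}$.
\end{proof}

\begin{lemma}\label{l:bounce}
Let $T_1,\dots,T_l$ be a chain with ratios in $]1/3,3[$, and prescribe the direction of the first trip. There is $K$ such that, for every $\kappa$, there are sets $P_t$ which are $(K,\kappa)$-admissible as $t\to\infty$ and have cost $e^{o(t)}$.

Up to errors $o(t)$, uniform on $P_t$, an orbit through $P_t$ runs for a time $T_1t$, then makes consecutive crossings of durations $T_1t,\dots,T_lt$ in the prescribed directions, and then runs for a time $T_lt$.
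\end{lemma}

\begin{proof}
Write $u:=\pi/2-|\theta|$. Choose $\vartheta\in\,]1/3,1/2]$ such that the ratios lie in $[\vartheta,1/\vartheta]$, and then a small $u_*$. Let $u_0,u_1,\dots,u_{n+1}\le u_*$ be any levels with ratios in $[\vartheta,1/\vartheta]$, and set $I_j:=[u_j,u_j+4u_j^2/a]$. We claim that some regular orbit has $u(x_j)\in I_j$ for all $j$.

Suppose that an increasing curve runs from $y=-1$ to $y=1$ with $u\in I_j$, and by symmetry that $\theta>0$. Where $k=1$, the value of $u$ at the exit is
\[
u'=u-2\arcsin p=u_j\big(1-2y+O(u_j)\big),
\]
and $k=1$ as long as this expression is at least $u/3$. So $u'$ sweeps $I_{j+1}$ along a subarc. On this subarc $2a\cot u'$ varies by more than $6$, so the unfolded height $y'+2a\cot u'$ covers an interval $[2m-1,2m+1]$. Hence $F$ maps a subarc onto an increasing curve from $y=-1$ to $y=1$ with $u\in I_{j+1}$. The claim follows by induction, since an increasing curve has only countably many non-regular points. If $u_{j+1}=u_j$, then $|y|\le1/4$ at $x_j$ and at $x_{j+1/2}$.

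Now choose the levels. Start with $\lfloor\sqrt t\rfloor$ levels equal to $u_*$. Descend to $2a/(T_1t)$ by halving, the first ratio being adjusted within $[1/2,1]$. Run through the levels $2a/(T_it)$. Climb back to $u_*$ in the symmetric way, and end with $\lfloor\sqrt t\rfloor$ levels equal to $u_*$. The starting cap fixes the directions.

For a fixed small $\delta_1$, only the $O(\log t)$ middle steps can be bad, and $\|DF\|=O(t)$ there. So for any $\eps$ the segment is tame when $t$ is large. Its ends lie in a fixed compact set. Let $P_t$ be its tube. By Lemma~\ref{l:tube} the cost is $e^{O(\sqrt t)}$. On $P_t$, a crossing at level $u_j$ lasts $2a/u_j+O(1)$, and the statement on durations follows.
\end{proof}

\subsection{Proof of the lower bound}
Let $\I(\mu)<\infty$, let $\mathcal V$ be an open neighborhood of $\mu$, and let $\eps>0$. We show that
\begin{equation}\label{e:low}
\varliminf_{t\to\infty}\frac1t\log\mathbf P_t(\mathcal V)\ge-\I(\mu).
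\end{equation}

Suppose first that $\rho\in\cB_0$. Both $\lambda$ and $h$ are integrals over the ergodic decomposition. So we may assume that $\mu-\beta_\rho=\sum_i\alpha_i\mu^i$ is a finite combination of measures as in Lemma~\ref{l:family}, at the price of an arbitrarily small increase of $\I$. If $\rho\ne0$, we may also assume that $T>(T'+T'')/2$ in \eqref{e:B0}.

Choose $\vartheta\in\,]1/3,1/2]$ with $T>(T'+T'')\vartheta/(1-\vartheta)$, and a large $l$. We use three chains, omitting those which vanish:
\begin{itemize}
\item an initial chain $T',\vartheta T',\dots,\vartheta^lT'$;
\item a constant chain of $l$ terms with sum $T-(T'+T'')(\vartheta+\dots+\vartheta^l)$;
\item a final chain $\vartheta^lT'',\dots,\vartheta T'',T''$.
\end{itemize}

Choose the parameters in the following order. Let $K$ be the union of the compact sets given by Lemmas~\ref{l:family} and \ref{l:bounce} for these measures and chains. Take $\kappa$ from Lemma~\ref{l:connect}. Take the admissible sequences, with $\eps'=\eps$, and a common $\delta$. Then take $\eta$, a common $\eta'$, and $n_0$. Finally fix, for each $i$, one family $\cF^i$ of passages, with cost $J^i$ and with time $t^i\ge n_0/\eps$.

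Consider the following schedule. It starts with the passages of the initial and of the constant chain. For each $i$ it continues with $N_i:=\lfloor\alpha_it/t^i\rfloor$ arbitrary members of $\cF^i$. It ends with the passage of the final chain.

Let $W$ be a vertical segment of length $\delta$ in $K$; it is a u-path. Apply Lemma~\ref{l:connect} and the definition of a passage alternately. For each schedule we obtain a subinterval of $W$ whose points follow the schedule, and whose final image has diameter at least $\delta$. Its length is at least
\[
e^{-o(t)}\prod_i(n_0J^i)^{-N_i}.
\]
The members of a family are disjoint. So a point of $W$, together with the lengths of the connections, determines the schedule. Summing over the schedules and integrating over parallel segments $W$, we obtain a set $E\subset\Sigma$ of area at least
\[
e^{-o(t)}\prod_i\Big(\frac{\#\cF^i}{n_0(n_0+1)J^i}\Big)^{N_i}\ge e^{-t(\I(\mu)+C\eps)-o(t)} .
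\]

Choose a deterministic time $s_t$ at which, up to $o(1)$, the part of the crossing of duration $T't$ that remains to be travelled is $E'$. If $T'=0$, take $s_t=0$. Choose the direction of the final chain so that the crossing of duration $T''t$ begins with $E''$.

Between these two crossings, the extra running times of Lemma~\ref{l:bounce} total at most $\eps t$ if $l$ is large. The connections and the errors of Lemma~\ref{l:family} total at most $C\eps t$. Hence the empirical measure of an orbit from $E$ during $[s_t,s_t+t]$ is within $C\eps+o(1)$ of $\mu$.

So for small $\eps$ and large $t$, we have $\mu_t\in\mathcal V$ for all the initial conditions $\Phi_{s_t+s}z$ with $z\in E$ and $0\le s\le2a$. By invariance, their Liouville measure is a constant times the area of $E$. Letting $\eps\to0$ proves \eqref{e:low}.

Suppose now that $\rho\in\cB_1$. By density we may assume that $\rho$ comes from a chain with ratios in $]1/3,3[$. Use the single passage of this chain, and let $s_t$ be the start of the observed time interval. The same argument gives $\mathbf P_t(\mathcal V)\ge e^{-o(t)}$. This completes the proof of the lower bound. \qed

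\begin{proof}[Proof of Proposition~\ref{p:good}]
By \eqref{e:up} and \eqref{e:low},
\[
\I(\mu)=-\inf_{\mathcal V\ni\mu}\varlimsup_{t\to\infty}\frac1t\log\mathbf P_t(\mathcal V).
\]
So $\I$ is non-negative and lower semicontinuous on a compact space. Ergodicity gives $\mathbf P_t\to\delta_{\bar\mu}$, hence $\I(\bar\mu)=0$. The other zeros follow from \eqref{e:I}. Finally, $\cB_1$ contains every Dirac mass $\delta_x$, but not $(\delta_{-a}+\delta_a)/2$, since a point that travels between the two ends spends a fixed fraction of its time near the middle. So $\I$ is not convex.
\end{proof}

\section{Large deviations of $C_t/t$}

\begin{proof}[Proof of Theorem~\ref{t:avg}]
We have $C_t/t=\mu_t(f)$. The contraction principle \cite[Theorem 4.2.1]{DZ} gives the large deviations principle, with
\[
J_f(v)=\min\{\I(\mu):\ \mu(f)=v\}.
\]
By Proposition~\ref{p:good}, $J_f$ vanishes between $\bar\mu(f)$ and $\beta_\U(f)$. It also vanishes on $\{\beta_x(f):|x|\le a\}$, which is an interval containing $\beta_\U(f)$. This proves the first part.

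For the example, let $\mu_*$ be the invariant probability on the horizontal periodic orbit along the axis. This orbit is regular, so $\I(\mu_*)=\lambda(\mu_*)\in\,]0,\infty[$. Choose smooth $f_1,f_2\colon\cX\to[0,1]$ as follows. The function $f_1$ equals $1$ on the support of $\beta_0$, and vanishes unless the abscissa lies in $[-a/6,a/6]$ and the velocity is nearly vertical. The function $f_2$ equals $1$ on the support of $\mu_*$, and vanishes outside a small neighborhood of it.

If this neighborhood is small enough, then
\begin{equation}\label{e:gap}
\inf\{\I(\mu):\ \mu(f_2)\ge1/4\}>0 .
\end{equation}
Otherwise compactness and lower semicontinuity would give a zero $\mu$ of $\I$ with $\mu\ge\mu_*/4$. This is impossible, because $\lambda-h$ is affine and non-negative, so that $\I(\mu)\ge\lambda(\mu_*)/4$. In particular $\bar\mu(f_2)<1/4$.

Let $f:=f_1+2f_2$. Then $\beta_0(f)=1$ and $\mu_*(f)=2$. Take $\mu\in\Delta$. If $\rho\in\cB_1$, then $\mu(f)\le1$. If $\rho\in\cB_0$, then $\rho\le3|\rho|\U$ by \eqref{e:B0}. Every complete crossing spends one sixth of its time over $[-a/6,a/6]$, so in this case $\mu(f_1)\le1/2$.

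It follows that $\bar\mu(f)<1$, and $J_f$ vanishes on $[\bar\mu(f),1]$ by the first part. It also follows that $\mu\in\Delta$ and $\mu(f)>1$ imply $\mu(f_2)>1/4$. By \eqref{e:gap}, $J_f$ is bounded away from $0$ on $]1,2]$. It is finite there, as the convex combinations of $\bar\mu$ and $\mu_*$ show.
\end{proof}

\end{document}
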